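\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Id}{\operatorname{Id}}

\title[Large deformations of Clemens manifolds]{The $\partial\bar\partial$-lemma for large deformations of Clemens manifolds}
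\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Friedman and Li, Clemens manifolds satisfy the $\ddb$-lemma and carry polarized Hodge structures as long as they stay close to the nodal threefolds from which they are built. We show that neither conclusion extends to the whole moduli space. The lemma continues to hold on an open dense set. But for every $k\geq103$ there is a Clemens manifold, obtained from a quintic and diffeomorphic to $\#_k(S^3\times S^3)$, in whose moduli space the lemma fails along a real hypersurface, with no jump in the Hodge numbers. Where the lemma holds, the Hodge--Riemann form takes more than $(k-101)/2$ different signatures. The proof uses non-algebraic K3 fibrations and the second variation of the volume.
\end{abstract}
\maketitle

\section*{Introduction}

In the 1980s, Clemens found a way to remove the second cohomology of a Calabi--Yau threefold $X$. Take $r$ disjoint smooth rational curves in $X$ with normal bundle $\cO(-1)^{\oplus2}$, whose classes span $H^4(X;\C)$ and satisfy a relation with no zero coefficient. Contracting them gives a nodal threefold $\overline X$ which can be smoothed \cite{Fr86}. Its small smoothings, the \textsl{Clemens manifolds}, have trivial canonical bundle and $b_2=0$. If $X$ is a quintic and the degrees of the curves have no common factor, they are diffeomorphic to the connected sum of $r+101$ copies of $S^3\times S^3$ \cite{Fr91}. The simplest example comes from two lines.

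Friedman \cite{Fr19} proved that the $\ddb$-lemma holds for Clemens manifolds outside a proper real analytic set. He suggested that it should hold for all small smoothings, and asked whether cup product polarizes the Hodge structure on $H^3$. Li \cite{Li} proved both statements. Chen \cite{Chen} extended them to ordinary double points in every dimension, and related results on semistable degenerations are due to Chen, Lee \cite{Lee} and Sano \cite{Sano}. Each of these theorems concerns a sufficiently small neighborhood of one singular fiber. To treat Clemens manifolds on the same footing as projective Calabi--Yau threefolds, one would want a polarized variation of Hodge structure over their entire moduli space, at least where the Hodge numbers do not jump.

The purpose of this paper is to disprove this global statement. Friedman's generic statement does extend to that moduli space, by analytic continuation, and we show that there it is best possible. More precisely (Theorem~\ref{main}), \emph{for every $r\geq2$ there are $r$ curves on a smooth quintic whose Clemens manifolds deform, with constant Hodge numbers, to manifolds on which the $\ddb$-lemma fails, and the failure occurs along a real hypersurface.} For $r=2$ the curves are two lines. Where the lemma holds, call the number of eigenvalues of the Hodge--Riemann form on $H^{2,1}$ which have the wrong sign the \textsl{index}. We show that \emph{on the same moduli space the index takes each of the values $0,1,\dots,\lfloor r/2\rfloor-1$, as well as a larger one.} So the locus where the lemma holds has more than $r/2$ connected components.

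The mechanism is easiest to see for two lines. Specialize the quintic to one with sixteen nodes whose small resolution is fibered by quartic surfaces, and let the base of the fibration break into two components, with parameter $t$. This is a Tyurin degeneration \cite{Tyurin}. Put one line over each component, contract the lines, and smooth the two nodes with parameter $q$. The fibers cease to be algebraic. As a result there is a class in $F^2H^3$ whose residue at the node of the base is a multiple of the hyperplane class, and this residue has \emph{positive} square. The Hermitian form on that class is, to leading order, proportional to
\[
\tfrac14\log(1/|t|)-2\log(1/|q|).
\]
The second term is the one found by Friedman and Li. Since $t$ and $q$ turn out to be independent, the first term can dominate. To obtain a large index, we use in addition fibers containing two rational curves whose classes span a hyperbolic plane.

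That the $\ddb$-lemma can be lost in a limit was shown for solvmanifolds by Angella and Kasuya \cite{AK}. Chen \cite{Chen} showed that certain non-K\"ahler Calabi--Yau manifolds of dimension at least four satisfy the lemma but not the Hodge--Riemann relations. A change of signature analogous to ours occurs on moduli spaces of triply periodic minimal surfaces \cite{ES}.

Section 1 expresses the Hermitian form through the volume and follows it across a conifold transition. Section 2 constructs the family of K3 fibrations. Section 3 computes the signatures, connects the family to the quintic, and proves the theorem. Section 4 lists some consequences and what remains open.

\section{Preliminaries on the Hermitian form}

A \textsl{node} is an ordinary double point, and a \textsl{volume form} is a generator of the dualizing sheaf. A \textsl{$(-1,-1)$-curve} is a smooth rational curve in the smooth locus of a threefold, with normal bundle $\cO(-1)^{\oplus2}$. Such curves deform uniquely with the threefold and can be contracted in families.

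Let $Z$ be a compact connected threefold with a volume form and at most nodes, and put $\TT^i_Z=\Ext^i(\Omega^1_Z,\cO_Z)$. Let $\widehat Z$ be a small resolution, with exceptional curves $C_i$. By \cite[\S\S3--4]{Fr86}, with no K\"ahler hypothesis, $\TT^i_Z=H^i(T_{\widehat Z})$ for $i=0,3$, and there is an exact sequence
\begin{equation}\label{Fseq}
0\to H^1(T_{\widehat Z})\to\TT^1_Z\to\bigoplus_i\C[C_i]\to H^2(\Omega^2_{\widehat Z})\to\TT^2_Z\to0.
\end{equation}
The map out of $\TT^1_Z$ records the deformations of the nodes, and the next one is the fundamental class map.

\begin{definition}
The threefold $Z$ is \textsl{admissible} if $H^1(\cO_Z)=0$, if $\TT^i_Z=0$ for $i=0,2,3$, and if each node is smoothed by some first order deformation. Two admissible threefolds are \textsl{linked} if they are joined by a finite chain of proper flat families of admissible threefolds over connected bases. We write $\fM(Z)$ for the set of isomorphism classes of smooth threefolds linked to $Z$, with the topology given by their Kuranishi spaces.
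\end{definition}

By \eqref{Fseq}, the conditions on $\TT^2_Z$ and on the nodes say that the $[C_i]$ span $H^2(\Omega^2_{\widehat Z})$ and that each occurs in a relation. So the threefold $\overline X$ of the introduction is admissible, and admissibility survives the contraction of further disjoint $(-1,-1)$-curves.

An admissible $Z$ has a smooth Kuranishi space. The nearby fibers are admissible, by semicontinuity and the duality between $\TT^i_Z$ and $H^{3-i}(\Omega^1_Z)$. The smooth fibers lie over the complement of a hypersurface, which is connected and dense. They therefore determine one component of the space of smooth admissible threefolds, and by openness of versality this component is locally constant as $Z$ varies. Hence $\fM(Z)$ is connected, and its members are deformation equivalent. It is the moduli space meant in the introduction.

If $Y$ is smooth and admissible, Serre duality and $T_Y\cong\Omega^2_Y$ give $h^{p,q}(Y)=0$ unless $p+q\in\{0,3,6\}$. Thus the Hodge--de Rham spectral sequence degenerates at $E_1$, and the Hodge numbers are constant on $\fM(Z)$. Let $\langle\cdot,\cdot\rangle$ be cup product, and put
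\[
\Theta(\alpha)=\ii\,\langle\alpha,\bar\alpha\rangle,\qquad\alpha\in F^2H^3(Y;\C).
\]
By \cite[Lemma 1.4 and Corollary 1.6]{Fr19}, $F^2$ is its own annihilator, and the $\ddb$-lemma holds for $Y$ exactly when $F^2\cap\overline{F}{}^2=0$, that is, when $\Theta$ is nondegenerate. In that case $F^2=H^{3,0}\oplus H^{2,1}$ orthogonally, and $\Theta$ is positive on $H^{3,0}$. The \textsl{index} of $Y$ is the number of positive eigenvalues of $\Theta$ on $H^{2,1}$. It is zero exactly when cup product polarizes $H^3(Y)$.

\begin{lemma}\label{wall}
Suppose that some member of $\fM(Z)$ satisfies the $\ddb$-lemma. Then, in the Kuranishi space of every member, the lemma holds precisely outside a nowhere dense real analytic set. If the index takes two values on $\fM(Z)$, then for some member this set has real codimension one.
\end{lemma}

\begin{proof}
Over a Kuranishi ball, $F^2$ is a holomorphic subbundle of a trivial bundle, and the set in question is the zero set of the real analytic function $\det\Theta$. The condition that the germ of $\det\Theta$ vanish identically is open and closed on $\fM(Z)$, so it never holds. A real analytic set of codimension at least two does not disconnect a ball. If all the zero sets were of this kind, the index of a general nearby fiber would be a locally constant function on $\fM(Z)$.
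\end{proof}

For a holomorphic family of threefolds with volume forms $(Y_s,\Omega_s)$, define
\[
V(s)=\ii\int_{Y_s}\Omega_s\wedge\overline\Omega_s.
\]
When the fibers are smooth, $s\mapsto[\Omega_s]$ is holomorphic and its differential takes values in $F^2$. The Levi form of $V$ is then the pullback of $\Theta$. Let $\Def(Y,\Omega)$ be the Kuranishi space of the pair; when $H^1(\cO_Y)=0$ it is the product of that of $Y$ with a parameter rescaling $\Omega$. If $Y$ is smooth and admissible, or a projective Calabi--Yau threefold, the differential identifies the tangent space of $\Def(Y,\Omega)$ with $F^2$ (compare \cite[\S2.7]{Fr19}).

\begin{lemma}\label{linalg}
Let $A_\tau=L\log(1/|\tau|)+O(1)$ be Hermitian forms on a fixed finite dimensional space, and suppose that their restrictions to the radical of $L$ tend to $A$ as $\tau\to0$. For small $\tau$, the form $A_\tau$ has at least as many positive eigenvalues as $L$ and $A$ together. The same holds for negative eigenvalues.
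\end{lemma}

\begin{proof}
Rescale a complement of the radical by $(\log(1/|\tau|))^{-1/2}$. The forms then converge to the orthogonal sum of $A$ and the nondegenerate part of $L$.
\end{proof}

The next statement is a variant of the results of \cite{Fr19,Li,Chen}. We need it without assuming the $\ddb$-lemma, and we derive it from the familiar logarithmic behavior of periods at a node \cite{CGH}.

\begin{proposition}\label{transfer}
Let $(Y,\Omega)$ be a smooth threefold with unobstructed deformations, and suppose that contracting some disjoint $(-1,-1)$-curves gives an admissible $Z$. Let $p$ be the number of positive eigenvalues of the Levi form of $V$ at the origin of $\Def(Y,\Omega)$. Then $Z$ has a smoothing on which $\Theta$ has at least $p$ positive eigenvalues. If the Levi form is nondegenerate, this smoothing satisfies the $\ddb$-lemma and has index $p-1$.
\end{proposition}

\begin{proof}
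Let $K=\Def(Z,\Omega)$. Near the $j$th node the family is $z_1^2+\dots+z_4^2=q_j$, with $dq_j\neq0$, and $\Omega$ is a unit times the residue form. Thus $|\Omega|=O(|z|^{-1})$. The ball $|z|<\varepsilon$ contributes $O(\varepsilon^4)$ to $V$, uniformly, so $V$ is continuous on $K$.

Let $v_j\in H^3$ be the vanishing cycle. Rescaling $z$ shows that $\langle\Omega,v_j\rangle$ is a unit times $q_j$, so we may assume that it equals $q_j$. Since $\langle v_i,v_j\rangle=0$, the Picard--Lefschetz formula shows that, for a universal choice of sign,
\[
\psi=[\Omega]\pm\frac1{2\pi\ii}\sum_jq_j\log q_j\cdot v_j
\]
is single valued where $\prod q_j\neq0$. It is also bounded. Indeed, while the arguments of the $q_j$ remain bounded, a flat homology class is represented by cycles which vary in a compact family outside the Milnor balls. Inside the balls they consist of copies of the disks $z=\sqrt{q_j}\,(\cosh a,\ii\,\nu\sinh a)$, with $a\geq0$ and $\nu\in S^2$, over which $|z|^{-1}$ has bounded integral. So $\psi$ is holomorphic on $K$, and
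\[
V=V_0+\frac{\kappa}{2\pi}\sum_j|q_j|^2\log|q_j|^2,\qquad V_0=\ii\langle\psi,\bar\psi\rangle,
\]
for a universal sign $\kappa$. We have $\kappa=1$. Otherwise the same formula near a quintic with one node, together with Lemma~\ref{linalg}, would give two positive eigenvalues of $\Theta$ on a smooth quintic.

By \eqref{Fseq}, contraction identifies $\Def(Y,\Omega)$ with a submanifold of $K$ on which the $q_j$ vanish and whose tangent space is $\bigcap\Ker dq_j$. On it $V_0=V$. Along a disk in $K$ on which every $q_j$ has a simple zero at $\tau=0$, the Levi form of $V$ on $K$ is
\[
\ddb V_0(0)+\frac1{2\pi}\sum_j\bigl(\log|q_j|^2+2\bigr)|dq_j(0)|^2+o(1).
\]
Both assertions now follow from Lemma~\ref{linalg}.
\end{proof}

\section{A family of K3 fibrations}

\subsection{Notation}
Our K3 surfaces are not assumed algebraic, and are allowed to have one node. A dot denotes the bilinear intersection form. Let $\sigma$ be a volume form on a K3 surface $D$. We use the following standard facts \cite{BW,Huy}.

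\begin{itemize}
\item[(a)] $\Ext^i(\Omega^1_D,\cO_D)=0$ for $i\neq1$. The space $\Def(D,\sigma)$ is smooth of dimension $21$, and its family is universal at every point.
\item[(b)] If $D$ is smooth, the class of $\sigma$ identifies $\Def(D,\sigma)$ with an open subset of the cone $\{\sigma\cdot\sigma=0\}\subseteq H^2(D;\C)$. The tangent space is $F^1H^2$.
\item[(c)] Let $C$ be a smooth rational curve of class $\delta$ in a smooth $D$, and let $\overline D$ be its contraction. The curve deforms over $\{\sigma\cdot\delta=0\}$. Contracting these deformations identifies $\Def(\overline D,\sigma)$ with the quotient of $\Def(D,\sigma)$ by the reflection in $\delta$. Near the node, the family over the quotient is $z_1^2+z_2^2+z_3^2=h$, where $h=(\sigma\cdot\delta)^2$.
\end{itemize}

In (c) we can write
\begin{equation}\label{sqrt}
\sigma=-\tfrac12\sqrt h\,\delta+\sigma^\perp,\qquad
\dot\sigma=-\frac{\dot h}{4\sqrt h}\,\delta+\dot\sigma^\perp,
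\end{equation}
where $\sigma^\perp$ is a holomorphic map from $\Def(\overline D,\sigma)$ to $\delta^\perp$, and a dot above a letter denotes a variation. In a family of smooth K3 surfaces over a disk, $C$ is a $(-1,-1)$-curve exactly when $\sigma\cdot\delta$ has a simple zero. Indeed, the derivative of $\sigma\cdot\delta$ is the extension class of the normal bundle sequence.

\subsection{The deformation space}
A \textsl{K3 fibration} over a nodal curve $B$ is a proper flat family $f\colon Y\to B$ of K3 surfaces, together with a generator $\Omega$ of $f_*\omega_{Y/B}\otimes\omega_B$. Trivialize $\omega_B$ over small open sets $U$. Over $U$, the fibration is induced by a map to some $\Def(D,\sigma)$. By universality, the germs of the spaces $U\times\Def(D,\sigma)$ along the graphs of these maps glue uniquely, with their families, once the forms are rescaled by the transition functions of $\omega_B$.

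We obtain a germ of a smooth morphism $\cN\to B$ along a section. Nearby sections give K3 fibrations over $B$. The same construction applies over a family of curves, using the relative dualizing sheaf. Let $E=E(Y)$ be the vertical tangent bundle of $\cN$ along the section. There is an exact sequence
\[
0\to\cO_B\to E\to\cT\to0,
\]
where $\cT$ is the bundle with fibers $\Ext^1(\Omega^1_D,\cO_D)$. Where the fibers are smooth, a section of $E$ is a one-form $\xi=\dot\sigma\,dz$ with values in $F^1H^2$.

We shall use repeatedly the following fact \cite{Kod,Dou,Kol}. If $\Gamma$ is a compact local complete intersection in a complex manifold and $H^1(N_\Gamma)=0$, then the Douady space is smooth at $\Gamma$, with tangent space $H^0(N_\Gamma)$.

\begin{lemma}\label{fib}
Let $Y\to\PP^1$ be a K3 fibration. Suppose that $Y$ has at most nodes and is smooth along at least three singular fibers. Then $H^1(\cO_Y)=\TT^0_Y=\TT^3_Y=0$, and:
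\begin{itemize}
\item[\rm(i)] If $Y$ is smooth, $H^0(E)$ maps onto the tangent space of $\Def(Y,\Omega)$, with kernel of dimension three.
\item[\rm(ii)] If $H^1(E)=0$, then $\dim\TT^2_Y=1$ and $Y$ is unobstructed.
\end{itemize}
\end{lemma}

\begin{proof}
The sheaves $R^if_*\cO_Y$ are $\cO$, $0$, $\cO(-2)$ for $i=0,1,2$. So $H^1(\cO_Y)=0$, and $H^i(f^*T_{\PP^1})$ has dimension $3,0,1,0$ for $i=0,1,2,3$. By (a), $\Ext^i(\Omega^1_{Y/\PP^1},\cO_Y)=H^{i-1}(\cT)$. The relative cotangent sequence therefore gives $\TT^3_Y=0$ and
\begin{gather*}
0\to\TT^0_Y\to H^0(T_{\PP^1})\to H^0(\cT)\to\TT^1_Y\to0,\\
0\to H^1(\cT)\to\TT^2_Y\to\C\to0.
\end{gather*}
A vector field on $\PP^1$ which lifts to $Y$ vanishes at three critical values, so $\TT^0_Y=0$. This proves (i). If $H^1(E)=0$, then $H^1(\cT)=0$, and the sections of $\cN$ give a deformation of $Y$ over a smooth base with surjective Kodaira--Spencer map. This proves (ii).
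\end{proof}

\subsection{A reducible model}\label{model}
Fix $m\geq0$ and $n\geq2$. Let $\cB\subseteq\PP^1\times\PP^1\times\Delta$ be the smooth surface $y'y''=t$, with fibers $B_t$ and relative dualizing sheaf $\omega=\cO(-1,-1)$. The curve $B_0$ is the union of $B'=\{y''=0\}$ and $B''=\{y'=0\}$. Given linear forms $l_0,l_1$ and quartic forms $g_0,g_1$ on $\PP^4$, the equations
\[
g_0=y'g_1,\qquad l_0=y''l_1
\]
define a family of quartic surfaces over $\cB$. Let $X_t\to B_t$ be its restriction, and let $H$ be the hyperplane class, so that $H\cdot H=4$. Adjunction provides a generator $\Omega$ over all of $\cB$. Over $B'$ we have a pencil of quartics in $\PP^3$, and over $B''$ a pencil of hyperplane sections of the threefold $\{g_0=0\}$. Put $\Sigma=\{l_0=l_1=g_0=g_1=0\}$.

For a smooth rational curve $C$ on a smooth quartic surface $D$, let
\[
\lambda_C\colon H^0(\cO_C(4))\to H^1(N_{C/D})\cong\C
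\]
be the coboundary of $0\to N_{C/D}\to N_{C/\PP^3}\to\cO_C(4)\to0$. On quartic forms, $\lambda_C$ is the variation of $\sigma\cdot[C]$. It is not identically zero on them, since $[C]$ is not proportional to $H$.

\begin{lemma}\label{choice}
The forms $l_0,l_1,g_0,g_1$ can be chosen so that the following hold.
\begin{itemize}
\item[\rm(i)] Both pencils are Lefschetz pencils on smooth threefolds, the fiber over the node of $B_0$ is smooth, and $\Sigma$ consists of sixteen reduced points.
\item[\rm(ii)] There are distinct points $c_2\in B''-\{0\}$ and $c_1,c_3,\dots,c_n$, $a_1,\dots,a_m\in B'-\{0,\infty\}$ with smooth fibers. The fiber over $c_i$ contains a $(-1,-1)$-curve $R_i$, and the fiber over $a_k$ contains two, $C_{k,+}$ and $C_{k,-}$. None of these curves meets $\Sigma$.
\item[\rm(iii)] The degrees $e_i$ of the $R_i$ satisfy $e_1=2m+1$ and $e_2=1$. The classes of $C_{k,\pm}$ span a plane $M_k\subseteq H^2$, of signature $(1,1)$, which contains $H$.
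\end{itemize}
\end{lemma}

\begin{proof}
Take a smooth quartic surface $\{l_1=g=0\}$ containing a line $R_2$. For a general linear form $l_0$ and a general cubic $g'$, we have $\lambda_{R_2}(l_0g')\neq0$. With $g_0=g+l_1g'$ and $g_1$ general, $R_2$ is then a $(-1,-1)$-curve over $y''=\infty$ which misses $\Sigma$. Such a line persists on an open set of quadruples. Within that set we choose $l_0$, then $(g_0,g_1)$, then $l_1$ very general. This gives (i).

For every $e\geq1$ there is a smooth quartic surface containing a smooth rational curve of degree $e$ \cite{Mori}. By (b) and (c), such quartics contain a dense Zariski open subset of an irreducible hypersurface in $|\cO_{\PP^3}(4)|$, whose very general point has Picard number two. The pencil over $B'$ meets each of these hypersurfaces transversally, at very general points, and away from $0$ and $\infty$. Since $\sigma\cdot H=0$ identically, every smooth rational curve in such a fiber is a $(-1,-1)$-curve.

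For $e\geq2$, the number $e^2+8$ is not a square. The Picard lattice of the fiber is then indefinite and anisotropic, so it has infinitely many isometries and infinitely many classes of square $-2$. Each such class is obtained from a smooth rational curve by reflections in smooth rational curves \cite[Chapter 8]{Huy}. Hence there are at least two such curves. There are no more, since each spans an extremal ray of the cone of curves. In particular, infinitely many fibers occur as $e$ varies, and we can choose the $a_k$ and the remaining $c_i$. All these curves meet the base curve of the pencil in finite sets, which $\{l_1=0\}$ avoids.
\end{proof}

For small $t\neq0$, the threefold $X_t$ is a smooth complete intersection of bidegrees $(1,1)$ and $(1,4)$ in $\PP^1\times\PP^4$. It is a small resolution of the quintic
\[
Q_t=\{l_0g_0=t\,l_1g_1\},
\]
whose nodes are the points of $\Sigma$. The exceptional curves are the sixteen constant sections. For all $t$, including $0$, these sections have normal bundle $\bigl(\cO(-1,0)\oplus\cO(0,-1)\bigr)|B_t$. The curves of Lemma~\ref{choice} deform to $X_t$. Since $H\in M_k$, the two curves $C_{k,\pm}$ remain in one fiber. We keep the same names for the deformed curves and points.

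\begin{lemma}\label{res}
There is a splitting $E(X_t)=E^\circ\oplus H\otimes\omega$ with $H^1(E^\circ)=0$. Consequently, let $\rho_p\in F^1H^2$ be given at finitely many smooth points $p\in B_t$ with smooth fibers. They are the residues of a meromorphic section of $E(X_t)$ with at most simple poles at these points, and no other poles, if and only if $\sum\rho_p\cdot H=0$. For $t=0$, one can also prescribe the component in $F^1\cap H^\perp$ of its residue at the node.
\end{lemma}

\begin{proof}
Let $E^\circ$ be the kernel of $\xi\mapsto\xi\cdot H\in\omega$. The constant vector $H$ splits this map, also at the nodal fibers, where it is invariant under the reflection. Varying $g_0,g_1$ and rescaling $\Omega$ gives global sections which generate $E^\circ$ wherever the fiber is smooth, and in particular at the node of $B_0$. So $E^\circ$ contains a quotient of a trivial bundle with finite colength, and $H^1(\cO_{B_t})=0$ gives $H^1(E^\circ)=0$. The rest is the residue theorem for $\omega$.
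\end{proof}

Contract the $R_i$ in the family, obtaining K3 fibrations $\overline X_t\to B_t$. From now on $\cN\to\cB$ is the germ attached to this family, and $\overline E=E(\overline X_0)$. Along $\overline X_t$ the function $h$ has a double zero at $c_i$. By \eqref{sqrt}, $E(\overline X_t)$ is thus obtained from $E(X_t)$ by allowing a simple pole at each $c_i$, with residue in $\C[R_i]$. This gives
\begin{equation}\label{Ebar}
0\to E^\circ\to\overline E\to\omega(c_1+\dots+c_n)\to0.
\end{equation}
The last bundle has degrees $n-2$ and $0$ on $B'$ and $B''$. So it is globally generated, and $H^1(\overline E)=0$.

\subsection{Two curves in one fiber}\label{two}
The union $C_{k,+}\cup C_{k,-}$ cannot be contracted. Instead we shall move the two curves into fibers at distance $2d$, contract them there, and open each node by an amount proportional to $d^2$. The construction has to remain holomorphic at $d=0$.

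We drop $k$ from the notation. Let $D$ be the fiber over $a$, let $\delta_\pm=[C_\pm]$, and choose coordinates $(z,t)$ on $\cB$ centered at $a$. We trivialize $\omega$ by $dz$. Write a point of $\Def(D,\sigma)$ as $x+\sigma'$, with $x\in M$ and $\sigma'\in M^\perp$. Complete the function $\sigma'\cdot\sigma'$ by $w\in\C^{19}$ to local coordinates on $M^\perp$. Since $\sigma'\cdot\sigma'=-x\cdot x$, the pair $(x,w)$ is a system of coordinates on $\Def(D,\sigma)$, and
\begin{equation}\label{coord}
\sigma=x+\pi(x\cdot x,w)
\end{equation}
with $\pi$ a holomorphic map to $M^\perp$. Both reflections act on $x$ alone. For $u\in M$, write $u_\pm=u\cdot\delta_\pm$. Along $X_0$ we have $x=zu^0(z)$, where $u^0\cdot H=0$ and $u^0_\pm(0)\neq0$.

For small $\epsilon\in\C$, let $J_\pm(\zeta)$ be the identity on $M\cap\delta_\pm^\perp$ and multiplication by $\sqrt{(\zeta\mp1)^2-\epsilon}$ on $\delta_\pm$. On the annulus $\frac14<|\zeta\mp1|<\frac12$ we take the branch close to $\zeta\mp1$.

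\begin{lemma}\label{Phi}
There are holomorphic maps to $GL(M)$, namely $\Phi(\zeta)$ on the region $|\zeta-1|,|\zeta+1|>\frac14$ and $G_\pm(\zeta)$ on the disks $|\zeta\mp1|<\frac12$, depending holomorphically on $\epsilon$, such that:
\begin{itemize}
\item[\rm(i)] $\Phi=J_\pm G_\pm$ on the two annuli;
\item[\rm(ii)] $\zeta^{-1}\Phi$ is holomorphic at $\infty$, with value $\Id$;
\item[\rm(iii)] for $\epsilon=0$, $(\Phi u)_\pm=(\zeta\mp1)u_\pm$, and hence $(G_\pm u)_\pm=u_\pm$.
\end{itemize}
\end{lemma}

\begin{proof}
The maps $J_+$, $J_-$ and $\zeta\Id$ are the transition functions, around $1$, $-1$ and $\infty$, of a rank two bundle on $\PP^1$ depending holomorphically on $\epsilon$. For $\epsilon=0$, the formula in (iii) is a global frame. Since $H^1(\cO_{\PP^1})=0$, this frame extends to small $\epsilon$. Multiplying on the right by a matrix depending only on $\epsilon$ gives (ii).
\end{proof}

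For small $b,d\in\C$, put
\[
\zeta=(z-b)/d,\qquad P(z)=d\,\Phi(\zeta)=(z-b)\,\zeta^{-1}\Phi(\zeta).
\]
On a fixed annulus around $z=0$, the map $P$ is invertible and holomorphic in $(z,b,d,\epsilon)$, including at $d=0$. There it equals $(z-b)\Id$, whatever the value of $\epsilon$.

Suppose that $d\neq0$, and that $(u(z),w(z))$ is a holomorphic map on a small disk about $z=0$, close to the one given by $X_0$. We associate to it a K3 fibration over the disk. Where $|\zeta-1|,|\zeta+1|>\frac14$, pull back the family over $\Def(D,\sigma)$ by $(x,w)=(Pu,w)$. This makes sense because $P=O(|z-b|+|d|)$. Where $|\zeta\mp1|<\frac12$, use the deformation space of the contraction of $C_\pm$. Its coordinates are $h=x_\pm^2$, the projection $x^\perp$ of $x$ to $\delta_\pm^\perp$, and $w$. We map to it by $w(z)$ and
\begin{equation}\label{cut}
h=d^2\bigl((\zeta\mp1)^2-\epsilon\bigr)\bigl((G_\pm u)_\pm\bigr)^2,\qquad x^\perp=d\,(G_\pm u)^\perp.
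\end{equation}
Here $(G_\pm u)_\pm$ is a unit. So $h\neq0$ on the annuli, and by (c) the families are canonically isomorphic there. We glue them.

For $\epsilon\neq0$ the total space is smooth. For $\epsilon=0$ it has two nodes, with smoothing parameter $\epsilon$. In that case
\begin{equation}\label{weier}
x_\pm=(z-b\mp d)\,u_\pm
\end{equation}
is holomorphic on the whole disk and defines a family of smooth surfaces, even for $d=0$. For $d\neq0$, our fibration is obtained from this family by contracting the $(-1,-1)$-curves $C_\pm$ over $z=b\pm d$.

\subsection{The global family}\label{global}
Let $U$ be a small polydisk with coordinates $(b_k,d_k,\epsilon_k)$, $1\leq k\leq m$. We modify $\cN\times U$ over a small disk about each $a_k$. Replace the chart with fiber coordinates $(x,w)$ by one with fiber coordinates $(u,w)$, glued over an annulus by $x=Pu$. The result is a germ of a smooth morphism $\cN'\to\cB\times U$. The fibration $\overline X_0$ gives a section $\Gamma$ over $B_0\times\{0\}$, with $u=u^0$.

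Let $S$ be the germ at $\Gamma$ of the Douady space of $\cN'$; we shrink it as needed. A point $s\in S$ consists of values of $t,b_k,d_k,\epsilon_k$ and a section over $B_t$. Near $c_i$, Weierstrass preparation writes $h$ along this section as a unit times $(z-c_i(s))^2-q_i(s)$. Write $\epsilon=(\epsilon_1,\dots,\epsilon_m)$.

\begin{proposition}\label{S}
The germ $S$ is smooth, and $(t,\epsilon)\colon S\to\C^{m+1}$ is a submersion. There is a tangent vector in the kernel of its differential along which all the $q_i$ and all the $d_k$ have nonzero derivative.
\end{proposition}

\begin{proof}
The curve $\Gamma$ is a local complete intersection in the manifold $\cN'$, and
\[
0\to E'\to N_\Gamma\to\cO_{B_0}^{\oplus(3m+1)}\to0.
\]
Since $\dot x=z\dot u$, the bundle $E'\subseteq\overline E$ consists of the sections with $\dot x(a_k)=0$ for all $k$. By \eqref{weier}, the coboundaries of $\partial/\partial b_k$ and $\partial/\partial d_k$ are represented on the $k$th annulus by $\dot x_\pm=-u^0_\pm$ and $\dot x_\pm=\mp u^0_\pm$, with $\dot w=0$. These extend over the disk as sections of $\overline E$, and they span $\overline E/E'$ at $a_k$. As $H^1(\overline E)=0$, these coboundaries span $H^1(E')$. Hence $H^1(N_\Gamma)=0$, and the variations of $t$ and $\epsilon$ can be prescribed freely.

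By \eqref{weier} and Weierstrass division, the fiber $\{t=0,\epsilon=0\}$ is the space of sections of $\cN$ over $B_0$, with tangent space $H^0(\overline E)$. By \eqref{Ebar} there is $\xi\in H^0(\overline E)$ such that $\xi\cdot H$ has a pole at every $c_i$ and vanishes at no $a_k$. The pole means that $\dot h(c_i)\neq0$, that is, $\dot q_i\neq0$. If $\dot d_k$ were zero, we would have $\dot x(a_k)=-\dot b_k u^0(0)$. This vector is orthogonal to $H$, contrary to the choice of $\xi$.
\end{proof}

Let $S^\circ\subseteq S$ be the connected open set where $t$ and all the $d_k$ are nonzero. Over $S^\circ$, the construction of \S\ref{two} gives a holomorphic family of K3 fibrations $Y_s\to B_t\cong\PP^1$. The only singularities of $Y_s$ are nodes, with smoothing parameters $q_i$ and $\epsilon_k$. The singular fibers of the two Lefschetz pencils persist, so Lemma~\ref{fib} applies.

We also need the following variant. For $0\leq j\leq m$, let $S^j\subseteq S$ be defined by $\epsilon_k=0$ for $k>j$. Over $S^j$, define $Y^j_s$ in the same way, except that near $a_k$, for $k>j$, we use the family of smooth surfaces given by \eqref{weier}. Thus $Y^m_s=Y_s$. For $s\in S^j\cap S^\circ$, the threefold $Y_s$ is the contraction of $2(m-j)$ disjoint $(-1,-1)$-curves in $Y^j_s$. The family $Y^0_s$ is defined on all of $S^0$ and contains the $\overline X_t$.

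\begin{lemma}\label{sections}
Over $S^\circ$, the fibrations $Y_s$ have sixteen disjoint sections which are $(-1,-1)$-curves and vary holomorphically. For $s\in S^0\cap S^\circ$ they come from the deformations to $Y^0_s$ of the constant sections of $\overline X_t$.
\end{lemma}

\begin{proof}
In the family of base curves over $S$, replace the disk about each $a_k$ by the curve $\{z-b=d\zeta\}$, with $\zeta\in\PP^1$. This changes nothing when $d\neq0$, and attaches a projective line when $d=0$. The total space is smooth by Proposition~\ref{S}. The three classifying maps of \S\ref{two} extend holomorphically to it.

For $d=0$, the families over the annuli in the $\zeta$-line differ only by the contraction of curves close to $C_+\cup C_-$. The points of $\Sigma$ lie off these curves. So neighborhoods of those points glue, and give a smooth morphism to the modified family of curves over all of $S$.

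At the origin of $S$, the classifying maps are constant on the new lines, and each of the sixteen sections extends over them as a constant. Its vertical normal bundle is a sum of two line bundles, each of degree $-1$ on one component and of degree $0$ on the others. Thus $H^0=H^1=0$. The section therefore extends uniquely over $S$, and the vanishing persists. On $\PP^1$, a rank two bundle without cohomology is $\cO(-1)^{\oplus2}$. The last assertion follows from uniqueness.
\end{proof}

For $s\in S^\circ$, let $Z_s$ be the threefold obtained from $Y_s$ by contracting these sections.

\section{The variation of the volume}

\subsection{The basic formula}
For a K3 fibration over $\PP^1$ with smooth total space, and $\xi=\dot\sigma\,dz\in H^0(E)$, put
\[
\Theta(\xi)=\int_{\PP^1}\bigl(\dot\sigma\cdot\overline{\dot\sigma}\bigr)\,\ii\,dz\wedge d\bar z.
\]
Near a singular fiber, \eqref{sqrt} shows that
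\begin{equation}\label{density}
\dot\sigma\cdot\overline{\dot\sigma}=-\frac{|\dot h|^2}{8|h|}+\dot\sigma^\perp\cdot\overline{\dot\sigma^\perp}.
\end{equation}
Since $h$ has a simple zero, the integral converges. It is continuous in families for the same reason.

\begin{lemma}\label{levi}
If $\xi$ is tangent to a holomorphic family of such fibrations, then the Levi form of $V$ on $\xi$ is $\Theta(\xi)$.
\end{lemma}

\begin{proof}
By Fubini's theorem, $V(s)=\int(\sigma\cdot\bar\sigma)\,\ii\,dz\wedge d\bar z$. Away from the singular fibers $\sigma$ is holomorphic in $s$, and we differentiate under the integral. Near a singular fiber, $\sigma\cdot\bar\sigma=-\frac12|h|+\sigma^\perp\cdot\overline{\sigma^\perp}$, and $\partial_s\bar\partial_s|h|=|\partial_sh|^2/(4|h|)$ as distributions. So the identity holds as distributions in $s$, and both sides are continuous.
\end{proof}

\subsection{The bundles $\cE^j$}
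For $A\in GL(M)$, let $A^*$ be the inverse of its transpose with respect to the intersection form, so that $Au\cdot A^*v=u\cdot v$. We define a vector bundle $\cE^j$ on the family of curves $B_t$ over $S^j$. Away from $a_1,\dots,a_j$ it is the vertical tangent bundle of $\cN$ along the section. Over the disk about $a_k$, for $k\leq j$, it is the trivial bundle with coordinates $(v,\dot w)\in M\oplus\C^{19}$. It is glued over the annulus by $\dot x=P^*v$, which is holomorphic also at $d_k=0$. Since $x\cdot\dot x=u\cdot v$, formula \eqref{coord} gives
\begin{equation}\label{var}
\dot\sigma=P^*v+d\pi(2u\cdot v,\dot w).
\end{equation}
The second term lies in $M^\perp$, and it is bounded when $v$ and $\dot w$ are. On the disks $|\zeta\mp1|<\frac12$ we read $P^*$ as the two-valued map $d^{-1}J_\pm^{-1}G_\pm^*$.

Given small $t$ and $\epsilon$, with $\epsilon_k=0$ for $k>j$, there is a point $s(t,\epsilon)\in S^j$ defined by the section of $\overline X_t$. At this point all $d_k$ and $q_i$ vanish, $b_k$ is the position of $a_k$ in $B_t$, and $x=(z-b_k)u$.

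\begin{lemma}\label{E}
\begin{itemize}
\item[\rm(i)] For $s\in S^j\cap S^\circ$, $\cE^j_s=E(Y^j_s)$.
\item[\rm(ii)] For $s=s(t,\epsilon)$, $\cE^j_s$ is obtained from $E(X_t)$ by allowing simple poles at the $c_i$, with residues in $\C[R_i]$, and at $a_1,\dots,a_j$, with residues in the $M_k$.
\item[\rm(iii)] $H^1(\cE^j_s)=0$ for all $s\in S^j$. Hence the spaces $H^0(\cE^j_s)$ form a holomorphic vector bundle.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), we need only look at the disks $|\zeta\mp1|<\frac12$. There
\[
\dot h=2x_\pm\dot x_\pm=2(G_\pm u)_\pm(G_\pm^*v)_\pm,\qquad\dot x^\perp=d^{-1}(G_\pm^*v)^\perp,
\]
so $v\mapsto(\dot h,\dot x^\perp)$ is a holomorphic isomorphism. Part (ii) holds because $P^*=(z-b)^{-1}\Id$ when $d=0$. In particular, at the origin $\cE^j$ contains $\overline E$ with torsion quotient. So its $H^1$ vanishes there, and (iii) follows by semicontinuity.
\end{proof}

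\begin{corollary}\label{adm}
The threefolds $Z_s$, $s\in S^\circ$, are admissible, and hence linked to one another.
\end{corollary}

\begin{proof}
Let $\widehat Y$ be a small resolution of $Y_s$. By Lemmas~\ref{fib} and~\ref{E} and by \eqref{Fseq}, the groups $H^1(\cO_{\widehat Y})$, $H^0(T_{\widehat Y})$ and $H^3(T_{\widehat Y})$ vanish, and the exceptional curves span a hyperplane of $H^2(\Omega^2_{\widehat Y})$. Each of them occurs in a relation, because the $q_i$ and $\epsilon_k$ have nonzero differentials. The hyperplane is the kernel of the pairing with the class of a fiber, which takes the value $1$ on each section. So the exceptional curves and the sixteen sections together span. The difference of two sections lies in the hyperplane, so every section occurs in a relation too.
\end{proof}

\subsection{The main estimate}
Fix $j$ and a point $s_0=s(t_0,\epsilon)\in S^j$ with $\epsilon_1,\dots,\epsilon_j\neq0$. By Proposition~\ref{S} there is a holomorphic disk $s(\tau)$ in $S^j$, with $s(0)=s_0$, on which $\epsilon$ is constant and all the $q_i$ and $d_k$ have simple zeros at $\tau=0$. We can also arrange whichever of the following applies:
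\[
\text{(A)}\quad t_0\neq0\ \text{ and }\ t=t_0;\qquad\qquad
\text{(B)}\quad t_0=0\ \text{ and }\ t=\tau^9.
\]
For small $\tau\neq0$, the threefold $Y^j_{s(\tau)}$ is smooth, and it is unobstructed by Lemmas~\ref{fib} and~\ref{E}.

For $\xi\in H^0(\cE^j_{s_0})$, let $\rho_k\in M_k$ be its residue at $a_k$, and let $\mu_i[R_i]$ be its residue at $c_i$. In case (B), let $\rho_0$ be its residue at the node, taken on $B'$. In case (A), put $\rho_0=0$. Define
\[
L(\xi)=9\,\rho_0\cdot\bar\rho_0+\sum_{k=1}^j\rho_k\cdot\bar\rho_k-\sum_{i=1}^n|\mu_i|^2.
\]

\begin{theorem}\label{estimate}
Let $\xi_\tau\in H^0(\cE^j_{s(\tau)})$ depend holomorphically on $\tau$. Then
\[
\Theta(\xi_\tau)=4\pi L(\xi_0)\log(1/|\tau|)+O(1).
\]
In case {\rm(A)}, if $\xi_0\in H^0(E(X_{t_0}))$, then $\Theta(\xi_\tau)$ tends to $\Theta(\xi_0)$, computed on $X_{t_0}$.
\end{theorem}

We draw the consequence that we need before giving the proof.

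\begin{corollary}\label{sign}
Let $\tau\neq0$ be small, and consider the Levi form of $V$ on $\Def(Y^j_{s(\tau)},\Omega)$. In case {\rm(A)} it is nondegenerate, with exactly $j+1$ positive eigenvalues. In case {\rm(B)}, with $j=m$, it has at least $m+2$ positive eigenvalues.
\end{corollary}

\begin{proof}
Since $H^1(\cE^j_{s(\tau)})=0$, every section is tangent to a family of fibrations. By Lemmas~\ref{fib} and~\ref{levi}, $\Theta$ is the pullback of the Levi form under a surjection with three-dimensional kernel.

\smallskip
\noindent(A) By Lemma~\ref{res}, taking residues maps $H^0(\cE^j_{s_0})$ onto the hyperplane
\[
\sum\rho_k\cdot H+\sum e_i\mu_i=0\quad\text{in}\quad M_1\oplus\dots\oplus M_j\oplus\C^n.
\]
On the ambient space $L$ is nondegenerate, with $j$ positive eigenvalues. The hyperplane is the orthogonal complement of $(H,\dots,H,-e_1,\dots,-e_n)$. On this vector $L$ equals $4j-\sum e_i^2$, which is negative because $e_1=2m+1$. So on the hyperplane $L$ is again nondegenerate, with $j$ positive eigenvalues.

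The radical of $L$ is therefore $H^0(E(X_{t_0}))=H^0(E^\circ)$. Its elements are tangent to families of fibrations, because $E^\circ$ is the normal bundle of the section of $X_{t_0}$ inside the submanifold $\{\sigma\cdot H=0\}$, and $H^1(E^\circ)=0$. The threefold $X_{t_0}$ is projective with $b_1=0$. By the Hodge--Riemann relations and Lemmas~\ref{fib} and~\ref{levi}, $\Theta$ has one positive eigenvalue and nullity three on this space.

Now Lemma~\ref{linalg} determines the signs of all but three eigenvalues of $\Theta$ on $H^0(\cE^j_{s(\tau)})$, and $j+1$ of them are positive. The other three are accounted for by the kernel.

\smallskip
\noindent(B) Let $\sigma_0$ be a volume form on the fiber over the node. Given $\alpha,\beta_0,\dots,\beta_m\in\C$, Lemma~\ref{res} provides a section $\xi$, depending linearly on them, with
\begin{gather*}
\rho_0=\alpha\sigma_0+\beta_0H,\qquad\rho_k=\beta_kH\quad(1\leq k\leq m),\\
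\mu_1=-\frac4{e_1}\sum_{k=0}^m\beta_k,\qquad\mu_2=4\beta_0,\qquad\mu_i=0\quad(i>2).
\end{gather*}
The coefficient of $H$ in $\rho_0$ is the one forced by the residue theorem on $B'$. Then
\[
L(\xi)=9|\alpha|^2\,\sigma_0\cdot\bar\sigma_0+20|\beta_0|^2+4\sum_{k=1}^m|\beta_k|^2-\frac{16}{e_1^2}\Bigl|\sum_{k=0}^m\beta_k\Bigr|^2.
\]
This is positive definite by the Cauchy--Schwarz inequality, since $16(\frac1{20}+\frac m4)<(2m+1)^2$. Extend these sections holomorphically in $\tau$, using Lemma~\ref{E}(iii). By the theorem, $\Theta$ is positive definite on their span, which has dimension $m+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{estimate}]
Remove fixed small neighborhoods of $a_1,\dots,a_j$, of the $c_i$, and in case (B) of the node. The integral over what remains is continuous at $\tau=0$. For the neighborhoods, recall that the integral of $|z|^{-2}\ii\,dz\wedge d\bar z$ over $\varepsilon<|z|<1$ is $4\pi\log(1/\varepsilon)$.

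\smallskip
\noindent\emph{Near $a_k$.} By \eqref{var} the integrand is $P^*v\cdot\overline{P^*v}+O(1)$, where $v=\rho_k+O(|z-b|+|\tau|)$. On $|z-b|\leq2|d|$, substitute $z=b+d\zeta$. The integral of $|P^*|^2$ becomes that of $|\Phi^*|^2$ over $|\zeta|\leq2$. This is a finite constant, because $\epsilon_k\neq0$ is fixed and the singularities are $O(|(\zeta\mp1)^2-\epsilon_k|^{-1})$. On $|z-b|\geq2|d|$, Lemma~\ref{Phi}(ii) gives
\[
P^*=(z-b)^{-1}\bigl(\Id+O(|d|/|z-b|)\bigr).
\]
So the contribution is $4\pi\,\rho_k\cdot\bar\rho_k\log(1/|d_k|)+O(1)$.

\smallskip
\noindent\emph{Near $c_i$.} Center the coordinate $z$ at $c_i(s(\tau))$. By \eqref{sqrt} and \eqref{density}, the integrand is
\[
-\frac{2|\nu|^2}{|z^2-q_i|}+O(1),\qquad\nu=\mu_i+O(|z|+|\tau|).
\]
By scaling, the disk $|z|\leq2|q_i|^{1/2}$ contributes $O(1)$. Outside it, $|z^2-q_i|^{-1}=|z|^{-2}(1+O(|q_i|/|z|^2))$. So the contribution is $-4\pi|\mu_i|^2\log(1/|q_i|)+O(1)$.

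\smallskip
\noindent\emph{Near the node, in case {\rm(B)}.} The fibers are smooth here, and $\xi_\tau=\gamma\,dy'/y'$, where $\gamma(y',y'',\tau)$ is a holomorphic function with values in $H^2$ and $\gamma(0)=\rho_0$. The functions $|y'|$ and $|y''|$ have bounded integrals against $|dy'/y'|^2$ over the annulus $y'y''=t$. So the contribution is $4\pi\,\rho_0\cdot\bar\rho_0\log(1/|t|)+O(1)$.

\smallskip
Adding these contributions gives the formula. If all residues vanish in case (A), the same bounds show that disks of radius $\varepsilon$ about the $a_k$ and $c_i$ contribute $O(\varepsilon^2+|\tau|^2\log(1/|\tau|))$. Letting first $\tau$ and then $\varepsilon$ tend to $0$ proves the last assertion.
\end{proof}

\subsection{Returning to the quintic}
It remains to link the $Z_s$ to a smooth quintic with disjoint curves contracted. The curves $C_{k,+}$ and $C_{k,-}$ meet on $Q_t$, so they must first be separated.

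\begin{lemma}\label{separate}
Let $Q$ be a quintic threefold containing a smooth quartic surface $D$, and let $C_+\neq C_-$ be $(-1,-1)$-curves of $Q$ lying on $D$. Then there are quintics arbitrarily close to $Q$ on which the deformations of $C_+$ and $C_-$ are disjoint.
\end{lemma}

\begin{proof}
Write $D=\{x_0=g=0\}$, with $g$ independent of $x_0$, and $Q=\{x_0f+lg=0\}$, with $f$ quartic and $l$ linear. Put $\lambda_\pm=\lambda_{C_\pm}$. In the family $x_0f+lg+\tau F$, a first order deformation of $C_\pm$ is a pair $\alpha_\pm\in H^0(\cO_{C_\pm}(1))$, $v_\pm\in H^0(N_{C_\pm/\PP^3})$ with $\alpha_\pm f+l\,dg(v_\pm)+F=0$. Along the deformed curve, $x_0=\tau\alpha_\pm+O(\tau^2)$. Thus
\begin{equation}\label{alpha}
\alpha_\pm f+F\in l\cdot\Ker\lambda_\pm.
\end{equation}

Let $\mathcal U_\pm$ be the Zariski open set of pairs $(l,f)$ with no common zero on $C_\pm$ and with $\lambda_\pm(f)\neq0$. The given pair lies in both sets, because $Q$ is smooth along the curves and their normal bundles have no sections. For $(l,f)\in\mathcal U_\pm$, multiplication by $f$ is an injection
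\[
H^0(\cO_{C_\pm}(1))\to H^0(\cO_{C_\pm}(5))/l\cdot\Ker\lambda_\pm.
\]
Both sides have dimension $\deg C_\pm+1$. So \eqref{alpha} determines $\alpha_\pm$ as a regular function of $(l,f,F)$. It suffices to show, for each $p\in C_+\cap C_-$, that $\alpha_+(p)-\alpha_-(p)$ is not identically zero. For then a general $(l,f)$ near the given pair, a general $F$, and a small $\tau\neq0$ give disjoint curves.

The functional $\lambda_\pm$ is nonzero on quartic forms and kills the multiples of the partial derivatives of $g$, which do not all vanish at $p$. So it is nonzero on the quartics vanishing at $p$. Choose $o\in C_+-C_-$ close to $p$, and let $\phi$ be a rational function on $C_+$ with divisor $p-o$. As $o\to p$ we can take $\phi\to1$. By continuity, a general quartic $f_0$ vanishing at $o$ satisfies
\[
\lambda_\pm(f_0)\neq0,\qquad\lambda_+(\phi f_0)\neq0.
\]
Let $l$ be a general linear form vanishing at $o$. Then $l(p)\neq0$, the zero of $l|C_+$ at $o$ is simple, and $o$ is the only common zero of $l$ and $f_0$ on $C_+\cup C_-$.

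Fix $F$ with $F(o)\neq0$, and let $f\to f_0$ with $f(o)\neq0$. Then $\alpha_-$ stays bounded, since $(l,f_0)\in\mathcal U_-$, while $\alpha_+(o)=-F(o)/f(o)$ tends to infinity. Suppose that $\alpha_+(p)=\alpha_-(p)$ identically. Then a limit point $\alpha$ of $\alpha_+/\|\alpha_+\|$ satisfies $\alpha(p)=0$ and $\alpha f_0\in l\cdot\Ker\lambda_+$. The function $\alpha/l$ vanishes at $p$ and has no pole except a simple one at $o$, so it is a nonzero multiple of $\phi$. This gives $\lambda_+(\phi f_0)=0$, a contradiction.
\end{proof}

\begin{proposition}\label{link}
There is a smooth quintic $X$ with $n+2m$ disjoint $(-1,-1)$-curves, which are deformations of the $R_i$ and the $C_{k,\pm}$, whose contraction $\overline X$ is linked to the $Z_s$.
\end{proposition}

\begin{proof}
Fix a small $t\neq0$, and let $Z$ be obtained from $X_t$ by contracting the $R_i$ and the sixteen sections. Equivalently, it is obtained from $Q_t$ by contracting the $R_i$. By the Lefschetz theorem, $H^4(X_t)$ has a basis consisting of $[R_2]$ and the common class of the sections, and $[R_i]=e_i[R_2]$. So $Z$ is admissible.

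The $C_{k,\pm}$ deform over a Kuranishi ball $K$ of $Z$. Let $K^\circ\subseteq K$ be the set where they are pairwise disjoint. Its complement is a closed analytic set, so $K^\circ$ is connected. Contracting the curves gives a family of admissible threefolds over $K^\circ$. We exhibit two of its members.

First, take $s\in S^0$ near $s(t,0)$. Contracting the sixteen sections in $Y^0_s$ gives a small deformation of $Z$. By Proposition~\ref{S} we can choose $s$ with all $d_k\neq0$. We then obtain a point of $K^\circ$, and the corresponding member of the family is $Z_s$.

Second, for each $k$, the quintics near $Q_t$ on which the deformations of $C_{k,+}$ and $C_{k,-}$ meet form a closed analytic set. It is proper by Lemma~\ref{separate}. So a general quintic $X$ near $Q_t$ is smooth, and all $n+2m$ curves are disjoint on it. Contracting the $R_i$ in $X$ gives a point of $K^\circ$, and the corresponding member is $\overline X$.
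\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $X$ be a compact complex threefold with trivial canonical bundle which satisfies the $\ddb$-lemma and has $H^i(\cO_X)=H^0(\Omega^i_X)=0$ for $i=1,2$. Let $\overline X$ be obtained by contracting $r$ disjoint $(-1,-1)$-curves whose classes span $H^4(X;\C)$ and satisfy a relation with all coefficients nonzero. The moduli space $\fM=\fM(\overline X)$ is connected, it contains all small smoothings of $\overline X$, and its members have trivial canonical bundle and the same Hodge numbers. Moreover:
\begin{itemize}
\item[\rm(i)] The locus $\mathfrak W\subseteq\fM$ where the $\ddb$-lemma fails is closed, real analytic and nowhere dense.
\item[\rm(ii)] For every $r\geq2$, one can choose a smooth quintic $X$ and $r$ curves on it so that $\mathfrak W$ contains a real hypersurface, and so that the members of $\fM$ are diffeomorphic to $\#_{r+101}(S^3\times S^3)$. On $\fM-\mathfrak W$ the index takes each of the values $0,1,\dots,\lfloor r/2\rfloor-1$, and also a value at least $\lfloor r/2\rfloor$. In particular, $\fM-\mathfrak W$ has more than $r/2$ connected components.
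\item[\rm(iii)] For $r=2$, part {\rm(ii)} holds for every smooth quintic and every pair of disjoint lines on it which are $(-1,-1)$-curves.
\end{itemize}
\end{theorem}

\begin{proof}
The first assertions were proved in Section 1. Part (i) follows from Friedman's theorem \cite{Fr19} that some smoothing satisfies the $\ddb$-lemma, together with Lemma~\ref{wall}.

For (ii), take $m=\lfloor r/2\rfloor-1$ and $n=r-2m$, and let $X$ be given by Proposition~\ref{link}. Then $\fM=\fM(Z_s)$ for every $s\in S^\circ$. One of the curves is a line, so their classes generate $H^4(X;\mathbb Z)$, and the smoothings are connected sums of copies of $S^3\times S^3$ \cite{Fr91}. Their Euler characteristic is $-200-2r$, so there are $r+101$ summands.

The admissible threefold $Z_{s(\tau)}$ is obtained from $Y^j_{s(\tau)}$ by contracting disjoint $(-1,-1)$-curves. We may therefore combine Corollary~\ref{sign} with Proposition~\ref{transfer}. Case (A) gives a member of $\fM-\mathfrak W$ of index $j$, for each $0\leq j\leq m$. Case (B) gives a member of $\fM$ on which $\Theta$ has at least $m+2$ positive eigenvalues. This is an open condition, so by (i) some member of $\fM-\mathfrak W$ has index at least $m+1$. The index is locally constant on $\fM-\mathfrak W$, which thus has at least $m+2>r/2$ components. By Lemma~\ref{wall}, $\mathfrak W$ contains a real hypersurface.

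For (iii), we have $m=0$ and $e_1=e_2=1$, so the two curves are lines. The triples consisting of a smooth quintic and two disjoint $(-1,-1)$-lines form a Zariski open subset of a projective bundle over the space of pairs of skew lines. This set is connected, so all the resulting threefolds $\overline X$ are linked.
\end{proof}

\section{Final remarks}

\begin{remark}
Choose a Kuranishi ball containing two members of different index, and a holomorphic disk through both. This gives a family over a disk of simply connected threefolds with trivial canonical bundle and constant Hodge numbers, in which the set where the $\ddb$-lemma fails is nowhere dense and contains a real curve. So the $\ddb$-lemma is not an open condition for the analytic Zariski topology, even for such manifolds. Likewise, the period map form $-\ii\,\ddb\log V$ of \cite{Pop,Lee} is a K\"ahler metric on the part of $\fM$ of index zero, but it degenerates along $\mathfrak W$ and is not positive definite on the rest of $\fM$.
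\end{remark}

\begin{remark}
Take $m=0$ and $n=2$, and contract only $\nu$ of the sixteen sections, where $2\leq\nu\leq16$. The proof of Corollary~\ref{adm} is unchanged, and the resulting family contains the contraction of two lines and $\nu$ sections in the projective threefold $X_t$. Since $X_t$ has Euler characteristic $-168$, the corresponding Clemens manifolds are diffeomorphic to $\#_{87+\nu}(S^3\times S^3)$. Corollary~\ref{sign} and Proposition~\ref{transfer} apply as before. Thus, for every $k\geq89$, some Clemens manifold diffeomorphic to $\#_k(S^3\times S^3)$ has a deformation on which the $\ddb$-lemma fails.
\end{remark}

\begin{remark}
We have not shown that $\mathfrak W$ is nonempty for every Clemens manifold. The argument needs a K3 fibration somewhere in the moduli space, and it gives nothing for $k\leq88$. Nor have we determined the largest value of the index. For the manifolds of Theorem~\ref{main}(ii), it lies between $\lfloor r/2\rfloor$ and $h^{2,1}=r+100$.
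\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} D. Angella and H. Kasuya, \emph{Cohomologies of deformations of solvmanifolds and closedness of some properties}, North-West. Eur. J. Math. \textbf{3} (2017), 75--105.

\bibitem{BW} D. Burns and J. Wahl, \emph{Local contributions to global deformations of surfaces}, Invent. Math. \textbf{26} (1974), 67--88.

\bibitem{CGH} P. Candelas, P. Green and T. H\"ubsch, \emph{Rolling among Calabi--Yau vacua}, Nuclear Phys. B \textbf{330} (1990), 49--102.

\bibitem{Chen} K.-W. Chen, \emph{On the Hodge structures of global smoothings of normal crossing varieties}, arXiv:2404.19229.

\bibitem{Dou} A. Douady, \emph{Le probl\`eme des modules pour les sous-espaces analytiques compacts d'un espace analytique donn\'e}, Ann. Inst. Fourier \textbf{16} (1966), 1--95.

\bibitem{ES} N. Ejiri and T. Shoda, \emph{The Morse index of a triply periodic minimal surface}, Differential Geom. Appl. \textbf{58} (2018), 177--201.

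\bibitem{Fr86} R. Friedman, \emph{Simultaneous resolution of threefold double points}, Math. Ann. \textbf{274} (1986), 671--689.

\bibitem{Fr91} R. Friedman, \emph{On threefolds with trivial canonical bundle}, in: Complex geometry and Lie theory, Proc. Sympos. Pure Math. \textbf{53}, Amer. Math. Soc., 1991, 103--134.

\bibitem{Fr19} R. Friedman, \emph{The $\partial\bar\partial$-lemma for general Clemens manifolds}, Pure Appl. Math. Q. \textbf{15} (2019), 1001--1028; arXiv:1708.00828.

\bibitem{Huy} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge Univ. Press, 2016.

\bibitem{Kod} K. Kodaira, \emph{A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds}, Ann. of Math. \textbf{75} (1962), 146--162.

\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996, Chapter I.

\bibitem{Lee} T.-J. Lee, \emph{Finite distance problem on the moduli of non-K\"ahler Calabi--Yau $\partial\bar\partial$-threefolds}, arXiv:2404.19125.

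\bibitem{Li} C. Li, \emph{Polarized Hodge structures for Clemens manifolds}, Math. Ann. \textbf{389} (2024); arXiv:2202.10353.

\bibitem{Mori} S. Mori, \emph{On degrees and genera of curves on smooth quartic surfaces in $\mathbb P^3$}, Nagoya Math. J. \textbf{96} (1984), 127--132.

\bibitem{Pop} D. Popovici, \emph{Holomorphic deformations of balanced Calabi--Yau $\partial\bar\partial$-manifolds}, Ann. Inst. Fourier \textbf{69} (2019), 673--728.

\bibitem{Sano} T. Sano, \emph{On Hodge structures of compact complex manifolds with semistable degenerations}, arXiv:2405.01291.

\bibitem{Tyurin} A. Tyurin, \emph{Fano versus Calabi--Yau}, in: The Fano Conference, Univ. Torino, 2004, 701--734.

\end{thebibliography}

\end{document}
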